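\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Power-law localization with Bernoulli potentials]{Power-law Localization for Random Operators on $\Z^d$ with Bernoulli Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove spectral and dynamical \textit{power-law} localization near both spectral edges for random operators on $\Z^d$, $d\ge2$, with hopping $|m-n|^{-r}$, $r\ge r_0(d)$, and an \textit{arbitrary} bounded non-constant i.i.d.\ potential. Bernoulli potentials are included, at every coupling.
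\end{abstract}
\maketitle

\section{Introduction}
In dimensions above one, the first proofs of the localization predicted by Anderson \cite{And58} came from the multi-scale analysis (MSA) of Fr\"ohlich-Spencer \cite{FS83}, later simplified by von Dreifus-Klein \cite{vDK89}. The method needs a Wegner estimate, which is usually deduced from regularity of the single-site distribution. Bernoulli potentials have no such regularity. For nearest-neighbor hopping they were treated on $\Z$ by Carmona-Klein-Martinelli \cite{CKM87}. After the work of Bourgain-Kenig \cite{BK05} in the continuum, localization near the spectral edge was proved on $\Z^2$ by Ding-Smart \cite{DS20}, on $\Z^3$ by Li-Zhang \cite{LZ22}, and recently in all dimensions $d\ge2$ by Li-Liu-Zhang \cite{LLZ26}. Imbrie \cite{Imb21} treated distributions with many atoms.

For polynomially decaying hopping, localization was proved for regular distributions by Aizenman-Molchanov \cite{AM93} and Jak\v si\'c-Molchanov \cite{JM99}. Shi \cite{Shi21} gave a MSA proof for H\"older continuous distributions and large decay exponents, and proposed the Bernoulli case as a target for the method. Jiang-Shi \cite{JS26a,JS26b} have since obtained much larger ranges of exponents, again under regularity assumptions. For long-range Bernoulli models, Liu-Shi-Zhang treated alloy-type potentials \cite{LSZ25} and, on $\Z$, exponentially decaying hopping with a rational symbol \cite{LSZ26}. In \cite{LSZ26} they list both power-law hopping and higher dimensions as open problems.

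In this paper we prove edge localization for the hopping $|m-n|^{-r}$ in every dimension $d\ge2$, with no regularity assumption on the distribution. Here $|\cdot|$ is the Euclidean norm, and $r$ exceeds a constant that depends only on $d$.

The Wegner estimates in \cite{BK05,DS20,LZ22,LLZ26} bound the Green's function by a stretched exponential of the scale, and a polynomial tail cannot absorb such a loss. We do not try to improve this bound. The obstruction is an eigenfunction whose long-range field nearly cancels, so that distant random variables hardly move its eigenvalue. But the same cancellation also decouples it from distant eigenfunctions. We therefore propagate a stretched exponential bound for the Green's function, together with a \textit{polynomial} bound for its Gaussian smoothing. The tail of the hopping sees only the latter. The polynomial bound comes from a probabilistic unique continuation principle, combined with a Fourier argument in which many Bernoulli variables act as one continuous variable.

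Several tools are adapted from elsewhere. Lemma \ref{expo} is a quantitative form of Odlyzko's argument \cite{Odl88}, and is close to the volume argument in the propagation lemma of \cite{LLZ26}. Chulaevsky \cite{Chu16} used characteristic functions to smooth Bernoulli alloy potentials with long tails. The resampling in \S3 follows Beck \cite{Bec91}. In \S5 we use ideas from \cite{Chu12,EK16}. Our estimates for the kernel $|x|^{-r}$ propagate smallness in an extension of Caffarelli-Silvestre type \cite{CS07}, as in \cite{RS20}; see \cite{FRR22} for lattice analogues.

The paper is organized as follows. In \S2 we state the Green's function estimate (Theorem \ref{msa}) and the localization theorem (Theorem \ref{mthm}). Theorem \ref{msa} is proved in \S3, its hypotheses are verified in \S4, and Theorem \ref{mthm} is proved in \S5. The appendix contains the estimates for the kernel.

\section{Main Results}
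\subsection{Random Operators with Polynomial Hopping}
Let $d\ge2$. Put $\mathcal T(m,n)=|m-n|^{-r}$ for $m\ne n$ and $\mathcal T(n,n)=0$. We study
\begin{equation}\label{model}
H_\omega=\lambda^{-1}\mathcal T+V_\omega,\qquad \lambda\in\R\setminus\{0\},
\end{equation}
where the $V_\omega(n)$, $n\in\Z^d$, are i.i.d.\ with distribution $\mu$. We assume only that ${\rm supp}(\mu)$ is compact and contains at least two points. The almost sure spectrum is $\Sigma=\sigma(\lambda^{-1}\mathcal T)+{\rm supp}(\mu)$.

After multiplying by $\pm\lambda$, it suffices to study the lower edge of
\[H=T+V,\qquad T=\pm\mathcal T.\]
We use this normalization everywhere except in the statement of Theorem \ref{mthm}. Fix $\Delta>0$ with $\mu([v-\Delta,v+\Delta])\le1-\Delta$ for all $v$. All potentials take values in ${\rm supp}(\mu)$, and the energy $E$ is within distance $1$ of $\Sigma$.

We write $\langle x\rangle=1+|x|$, $B(x,s)$ for balls, and $\|\cdot\|$ for $\ell^2$, $L^2$ and operator norms. Constants $C,c>0$ may depend on $d,r,\mu$. However, \textit{when $C$ is the power of a length or a cardinality, as in $N^C$, it depends only on $d$}.

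\subsection{Splitting of the Hopping}
Let $\T_N=\Z^d/N\Z^d$. Convolution operators act on $\T_N$ through their action on periodic functions. Let $\phi_u$ be the Gaussian on $\R^d$ with $\hat\phi_u(\theta)=e^{-u^2|\theta|^2}$. For $u\ge1$ define
\[P_uf(\xi)=\sum_{y\in\Z^d}\phi_u(\xi-y)f(y).\]
This maps $\ell^2(\Z^d)$ to $L^2(\R^d)$, and $\ell^2(\T_N)$ to $L^2(\R^d/N\Z^d)$.

By scaling, $T(x,0)=c_*\int_0^\infty\phi_t(x)t^{d-r-1}dt$ for $x\ne0$, with a real constant $c_*$. For $1\le w\le u\le\infty$, let $K_{w,u}$ be convolution with $c_*\int_{2w}^{2u}\phi_{\sqrt{t^2-2w^2}}\,t^{d-r-1}dt$. Define
\[T_w=T-P_w^*K_{w,\infty}P_w,\qquad H_w=T_w+V,\qquad G_w=(H_w-E)^{-1},\]
and $H_\infty=H$, $G=G_\infty$. Then $H_u=H_w+P_w^*K_{w,u}P_w$, and
\begin{equation}\label{basic}
\begin{gathered}
|T_w(x,y)|\le C\langle x-y\rangle^{-r}e^{-c|x-y|^2/w^2},\\
\|K_{w,u}\|\le Cw^{d-r},\qquad \|P_uf\|\le\|P_wf\|\le C\|f\|.
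\end{gathered}
\end{equation}
The resolvent identity reads
\begin{equation}\label{res}
G-G_w=-G_wP_w^*K_{w,\infty}P_wG=-GP_w^*K_{w,\infty}P_wG_w.
\end{equation}
On $\T_N$ put $\hat f(\theta)=\sum_xf(x)e^{-i\theta\cdot x}$ for $\theta\in\frac{2\pi}N\Z^d$. For $\rho\le1$, let $\Pi_\rho$ be the projection onto the frequencies $|\theta|\le\rho$. Since $\|P_wf\|^2=N^{-d}\sum_\theta e^{-2w^2|\theta|^2}|\hat f(\theta)|^2$, we have
\begin{equation}\label{low}
e^{-w^2\rho^2}\|\Pi_\rho f\|\le\|P_wf\|\le C\|\Pi_\rho f\|+Ce^{-w^2\rho^2}\|f\|.
\end{equation}

\subsection{Green's Function Estimate}
Let $C_0(d)$ and $C_*(d)$ be the integers in Lemmas \ref{anti} and \ref{sparse}. The following parameters depend only on $d$:
\begin{gather*}
A=12d,\quad C_1=20dC_*+2,\quad C_2=100dC_0C_1,\\
a=AC_1,\quad b=3a,\quad\alpha=400bC_2,\quad J=8\alpha4^d.
\end{gather*}
Put $\tau=r/100$ and $p=r/(20\alpha)$. To a large integer scale $\ell$ we attach
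\[L=\ell^b,\qquad R=L^{C_2},\qquad\ell_+=\ell^\alpha=R^{400},\qquad L_+=\ell_+^b.\]
We take $r_0(d)$ so large that, for $r\ge r_0(d)$, every factor $L_+^C$ below is at most $\ell^{p/10}$.

\begin{defn}
Let $w=\ell^a$. The torus $\T_L$, with its potential, is \textbf{good} if $G_\ell$ and $G_w$ exist and, for all $x,y$,
\begin{itemize}
\item[(G1)] $|G_\ell(x,y)|<\exp(\ell-|x-y|/\ell)$;
\item[(G2)] $\|P_\ell G_\ell P_\ell^*\|_{\rm HS}\le\ell^\tau$;
\item[(G3)] $\|P_wG_w\delta_x\|\ge\exp(-w^2\ell^{1-2A})$.
\end{itemize}
\end{defn}

\begin{defn}
A site $x$ is \textbf{regular} if there is a real function $g$ on $\Z^d$, supported in $B(x,\ell^3)$, such that
\[\|(H_\ell-E)g-\delta_x\|\le e^{-\ell^{3/2}},\quad\|g\|\le e^\ell,\quad\|P_\ell g\|\le\ell,\quad\Big|\sum_yg(y)\Big|\ge\ell^{-1}.\]
We call $g$ a \textit{profile} at $x$. Regularity depends only on the potential in $B(x,\ell^3)$, so it also makes sense on large tori. Let $V'(x)$ be an independent copy of $V(x)$, and $t=V'(x)-V(x)$. The site is \textbf{active} if $|t|\ge\Delta$ and it has a profile with $\ell^{-1}\le|1+tg(x)|\le\ell$.
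\end{defn}

\begin{thm}\label{msa}
Let $d\ge2$, $r\ge r_0(d)$ and $\ell\ge\underline\ell(d,r,\mu)$. Suppose that at the energy $E$ and the scale $\ell$,
\begin{itemize}
\item[(\textbf{P1})] $\PP(\T_L\text{ is not good})\le\ell^{-p}$,
\item[(\textbf{P2})] $\PP(0\text{ is active})\ge\ell^{-1}$.
\end{itemize}
Then {\rm(\textbf{P1})} and {\rm(\textbf{P2})} hold at the energy $E$ and the scale $\ell_+$.
\end{thm}

\subsection{Power-law Localization}
\begin{thm}\label{mthm}
For every $d\ge2$ there are $r_0(d),c_d>0$ such that the following holds. Let $r\ge r_0(d)$ and $\lambda\ne0$, and let $\mu$ be any compactly supported distribution that is not a point mass. Then there is $\delta>0$ such that, with $I=[\min\Sigma,\min\Sigma+\delta]\cup[\max\Sigma-\delta,\max\Sigma]$, the operator \eqref{model} satisfies
\begin{equation}\label{dl}
\mathbb E\sup_{|f|\le1}\big|\langle\delta_x,(f1_I)(H_\omega)\delta_y\rangle\big|\le C\langle x-y\rangle^{-c_dr}.
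\end{equation}
The supremum is over Borel functions, and $C=C(d,r,\mu,\lambda)$. Almost surely the spectrum in $I$ is pure point, with a complete system of eigenfunctions satisfying $|\psi(n)|\le C_\psi\langle n\rangle^{-c_dr/2}$.
\end{thm}

\begin{rem}
We have not optimized $r_0(d)$. The proof uses analyticity of the kernel, so it does not cover the maximum norm used in \cite{Shi21}. The assumption $d\ge2$ is essential at one place, in Lemma \ref{weg}, where the complement of several disjoint balls must be connected.
\end{rem}

\section{Proof of Theorem \ref{msa}}
Write $P=P_\ell$, $K=K_{\ell,\infty}$ and $\cG=PG_\ell P^*$. A \textit{cube} is a set of sites $z+[-L/2,L/2)^d$, which we regard as a copy of $\T_L$. A torus $\T_N$ is \textbf{fully good} if all its cubes are good. We will compare the potential on $\T_{L_+}$ with a fully good potential that differs from it on at most $J$ cubes.

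\subsection*{Deterministic part}
\begin{lem}\label{glue}
Let $\T_N$ be good with $N=L$, or fully good with $L\le N\le L_+$.
\begin{itemize}
\item[(i)] $|G_\ell(x,y)|\le\exp(2\ell-c|x-y|/\ell)$ and $\|\cG\|_{\rm HS}\le\ell^{2\tau}$. Moreover, $\|e^\varphi\cG e^{-\varphi}\|\le C\ell^{2\tau}$ for every $2\ell^{-3}$-Lipschitz function $\varphi$.
\item[(ii)] For $\ell\le u\le\infty$ we have $\|G_u\|\le e^{C\ell}$ and
\begin{equation}\label{neu}
G_u=G_\ell-G_\ell P^*\cK_uPG_\ell,\qquad\cK_u=(1+K_{\ell,u}\cG)^{-1}K_{\ell,u},
\end{equation}
with $\|\cK_u\|\le C\ell^{d-r}$. If $u\ge\ell^3$, then $|G_u(x,y)|\le\exp(C\ell-2|x-y|/u)$.
\item[(iii)] $\|\Pi_{\rho_0}G\delta_x\|\ge\exp(-\ell^{2a})$ for all $x$, where $\rho_0=\ell^{1-A}$.
\end{itemize}
Parts {\rm(i)} and {\rm(ii)} use only {\rm(G1)} and {\rm(G2)}.
\end{lem}

\begin{proof}
Let $g_y$ be the column $G_\ell\delta_y$ of the cube centered at $y$, cut off to $B(y,L/4)$. By (G1) and \eqref{basic}, on $\T_N$ we have
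\begin{equation}\label{param}
|((H_\ell-E)g_y-\delta_y)(x)|\le\exp(-c(L+|x-y|)/\ell).
\end{equation}
A Neumann series now gives the first bound in (i). The estimate \eqref{param} also holds if the cube is centered anywhere in $B(y,L/8)$. Hence the corresponding columns agree with the column $G_\ell\delta_y$ of $\T_N$ up to $e^{-cL/\ell}$. By (G2), the restriction of $\cG$ to functions on a unit cell therefore has Hilbert-Schmidt norm at most $\ell^\tau+1$. Summing over cells gives the second bound. The kernel of $\cG$ is at most $\exp(C\ell-c|\xi-\xi'|/\ell)$, and splitting it at distance $\ell^3$ gives the third.

If $\varphi$ is $2/u$-Lipschitz, then $\|e^\varphi K_{\ell,u}e^{-\varphi}\|\le C\ell^{d-r}$. So the Neumann series for $\cK_u$ converges, and for $u\ge\ell^3$ it also converges with these weights. This proves (ii).

Let $w=\ell^a$. By (ii), applied both to $\T_N$ and to the cube centered at $x$, their columns $G_w\delta_x$ agree up to $e^{-cL/w}=e^{-cw^2}$. Thus (G3) and \eqref{res} give $\|P_wG\delta_x\|\ge\exp(-2w^2\ell^{1-2A})$. Now (iii) follows from \eqref{low}.
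\end{proof}

Suppose that $\T_N$ is fully good, and that $x$ has a profile $g$ once $V(x)$ is replaced by $V(x)-t$. Put $\kappa=1+tg(x)$. Then $(H_\ell-E)g-\kappa\delta_x$ has norm $O(e^{-\ell^{3/2}})$ and a Gaussian tail outside $B(x,2\ell^3)$. Lemma \ref{glue} gives
\begin{equation}\label{prof}
|\kappa G_\ell(y,x)-g(y)|\le e^{-\ell-|y-x|/\ell^3},\qquad\|P(\kappa G_u\delta_x-g)\|\le\ell^{-r/2}\quad(u\ge\ell).
\end{equation}

For a real source $\sigma$, define its \textit{long-range field} $h_\sigma=KPG\sigma=\cK_\infty PG_\ell\sigma$. Then
\begin{equation}\label{field}
G\sigma=G_\ell\sigma-G_\ell P^*h_\sigma.
\end{equation}
The next lemma finds a region where this field varies slowly and controls $P_RG\sigma$.

Let $\cC\subset\T_{L_+}$ consist of $m$ sites and be covered by $J$ balls of radius $\Phi/\rho$, where
\begin{equation}\label{adm}
\Phi\ge\ell,\qquad(\Phi/\rho)^{3C_0}\le R,\qquad\gamma:=m\rho\log\ell\le\ell^{-10d}.
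\end{equation}
Merging the balls at most $J$ times, we find an integer $s_*\in[\Phi/\rho,C\Phi/\rho]$ and a $10s_*$-separated set $Z$ of at most $J$ sites with $\cC\subset\{D\le s_*/10\}$, where $D={\rm dist}(\cdot,Z)$. These do not depend on the potential. Put
\[W=\gamma^{-1/2},\qquad\|f\|_s=\|e^{-\gamma(s-D)_+}f\|.\]

\begin{lem}\label{flat}
Let $N=L_+$ and let $\T_N$ be fully good. Suppose that $\|\Pi_\rho G\sigma\|\ge e^{-\Phi}\|\sigma\|$ for all $\sigma\in\ell^2(\cC)$. Then there is an integer $s\in[s_*/2,s_*]$ such that $[\sigma]:=\|h_\sigma\|_s$ has the following properties for all $\sigma\in\ell^2(\cC)$.
\begin{itemize}
\item[(a)] $[\sigma]\ge e^{-C\Phi}\|\sigma\|$ and $\|P_RG\sigma\|\le R^r[\sigma]$.
\item[(b)] There is a linear splitting $h_\sigma=h^\flat_\sigma+h^\sharp_\sigma$ with
\begin{gather*}
\|h_\sigma^\sharp\|_s\le\ell^{-r/2}[\sigma],\qquad\|1_{D\ge R^5}h_\sigma^\flat\|\le2\ell^{-r/2}[\sigma],\\
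|\nabla^kh^\flat_\sigma|\le C_k\gamma^{5k/6}e^{\gamma(s-D)_+}[\sigma]\qquad(k\ge0).
\end{gather*}
\item[(c)] There is a point $\xi_\sigma$ with $D(\xi_\sigma)\ge s$ such that $|\langle Pg(\cdot-\xi),h_\sigma^\flat\rangle|\ge N^{-d}[\sigma]$ for every $\xi\in B(\xi_\sigma,W)$ and every profile $g$ at $0$ of any potential.
\end{itemize}
\end{lem}

\begin{proof}
Let $\|\sigma\|=1$, $\psi=G\sigma$, $h=h_\sigma$ and $Q_s(\sigma)=\|1_{D\ge s}h\|^2$.

{\bf Step 1: Choice of $s$.} For $s_*/2\le s\le s_*$ consider
\[f=G_\ell\sigma-G_\ell P^*1_{D<s}h=\psi+G_\ell P^*1_{D\ge s}h.\]
The first expression gives $|f|\le e^{C\ell}$ everywhere and $|f|\le e^{-cs/\ell}$ on $\{D\ge2s\}$. The second gives $\|P(f-\psi)\|\le\ell^{2\tau}Q_s^{1/2}$ and
\[Tf=T_\ell f+P^*h+P^*K\cG1_{D\ge s}h.\]
Hence $|Tf|\le CQ_s^{1/2}+e^{-cs/\ell}$ on $\{D\ge4s\}$. We may thus apply Lemma \ref{anti}, with radius $2s$, to $e^{-C\ell}1_{D\le2s}f$. Part (a) of that lemma, at $s=s_*$, yields
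\[e^{-\Phi}\le\max_{|\theta|\le\rho}|\hat\psi(\theta)|\le e^{C\ell+Cs_*\rho}\big(Q_{s_*}^{1/2}+e^{-cs_*/\ell}\big)^c.\]
Since $s_*/\ell\ge\ell\Phi$, we get $Q_{s_*}(\sigma)\ge e^{-C\Phi}$. Also $Q_0(\sigma)\le e^{C\ell}$.

The $Q_s$ are quadratic forms on $\ell^2(\cC)$ that decrease in $s$. Let the integer $s\in[0,s_*]$ maximize $\log\det Q_s+\gamma s$. Then $\gamma(s_*-s)\le Cm\Phi$, so $s\ge s_*/2$. For $t\ge0$ we have $Q_{s-t}\ge Q_s$ and $\det Q_{s-t}\le2e^{\gamma t}\det Q_s$. These imply $Q_{s-t}\le2e^{\gamma t}Q_s$. Therefore
\begin{equation}\label{QS}
Q_s(\sigma)\le[\sigma]^2=\int_0^\infty2\gamma e^{-2\gamma t}Q_{s-t}(\sigma)\,dt\le4Q_s(\sigma).
\end{equation}
Lemma \ref{anti}(b) gives $\|P_tf\|\le N^Ct^rQ_s^{1/2}$ for some $t\le Cs^{C_0}\le R^{1/2}$. This proves (a).

{\bf Step 2: The splitting.} We use an Ehrenpreis cutoff. Let $k_0=\lceil2\gamma s\rceil+2d$, $\epsilon_j=C'\gamma/j$ and $\varrho=\sum_{j\le k_0}\epsilon_j\le C\gamma\log\ell$, with $C'$ large. Let $\hat\chi$ be the convolution of $1_{B(0,2\varrho)}$ with standard mollifiers of radii $\epsilon_1,\dots,\epsilon_{k_0}$. It equals $1$ on $B(0,\varrho)$ and vanishes outside $B(0,3\varrho)$. Its derivatives of order $n\le k_0$ are at most $n!(C/C'\gamma)^n$.

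The symbol $\hat K(\theta)=c_*\int_{2\ell}^\infty e^{-(t^2-2\ell^2)\theta\cdot\theta}t^{d-r-1}dt$ is holomorphic in the complex ball of radius $|\theta|/3$ about a real $\theta\ne0$. It is bounded there by $C\ell^{d-r}e^{-c\ell^2|\theta|^2}$. Let $K^\sharp$ have symbol $(1-\hat\chi)\hat K$. Cauchy's estimate and integration by parts give
\[|K^\sharp|\le C\ell^{-r}\Psi,\qquad|\nabla^k\chi|\le C_k\varrho^{k+d}\Psi,\qquad\Psi(x)=\min_{0\le n\le k_0}n!(4\gamma|x|)^{-n}.\]
The function $\Psi(x)e^{\gamma\min(|x|,s)}$ is bounded and has integral at most $C\gamma^{-d}$. The same is true of its supremum over $B(x,1/\gamma)$.

Set $h^\flat=\chi*h$ and $h^\sharp=K^\sharp P\psi$. The derivative bounds in (b) follow from Cauchy-Schwarz. By \eqref{field} and Lemma \ref{glue}(i),
\[\|P\psi\|_s\le C\ell^{2\tau}[\sigma]+e^{C\ell-\gamma s/2}\le C\ell^{2\tau}[\sigma],\]
because $\gamma s\ge\frac12\Phi\log\ell$. Young's inequality then gives the bound on $h^\sharp$.

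Next let $u=R^3$. We have $h=K_{\ell,u}P\psi+h'$ with $\|h'\|\le Cu^{d-r}\|P_u\psi\|\le R^{-r}[\sigma]$. By \eqref{field}, $h=\cK_uPG_\ell\sigma+(1+K_{\ell,u}\cG)^{-1}h'$. The first term decays at rate $1/u$, so its norm on $\{D\ge R^5\}$ is at most $e^{-R}$. This proves (b).

{\bf Step 3: A ball where $h^\flat$ is nearly constant.} By \eqref{QS} and (b), $\|1_{D\ge s}h^\flat\|\ge[\sigma]/3$. By Young's inequality, the function $F(\xi)=\sup_{B(\xi,2W)}|\nabla h^\flat|$ satisfies $\|F\|_s\le C\gamma(\log\ell)^{d+1}[\sigma]$. Hence some $\xi_\sigma\in\{D\ge s\}$ satisfies
\[|h^\flat(\xi_\sigma)|\ge cN^{-d/2}[\sigma],\qquad F(\xi_\sigma)\le\gamma^{5/6}|h^\flat(\xi_\sigma)|.\]
On $B(\xi_\sigma,2W)$ we then have $h^\flat=h^\flat(\xi_\sigma)(1+O(\gamma^{1/3}))$. A profile satisfies $|\int Pg|\ge1/\ell$ and $\|Pg\|_{L^1}\le C\ell^{1+3d/2}$, and $Pg$ has a Gaussian tail outside $B(0,2\ell^3)$. Since $\gamma\le\ell^{-10d}$, (c) follows.
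\end{proof}

\subsection*{Probabilistic part}
Call $\psi$ a \textit{solution outside $\cC$} if it is real and $(H-E)\psi$ is supported in $\cC$. In the next two lemmas $L\le N\le L_+$.

\begin{lem}\label{expo}
Let $F,\cC,\cR\subset\T_N$ with $F\cap\cC=\emptyset$. Let $n\ge|\cC|+\ell$ and $\eta\le e^{-\ell}$, and fix $V$ outside $F$. Suppose that for at least one choice of $V|_F$,
\begin{equation}\label{inj}
\|G\|\le1/\eta,\qquad\|\Pi_\rho G\zeta\|+\|1_\cR G\zeta\|\ge\eta\|\zeta\|\quad\text{for all }\zeta\in\ell^2(F).
\end{equation}
Then, with probability at least $1-e^{-n}$ in $V|_F$, every unit solution $\psi$ outside $\cC$ has the following property. If $\|\Pi_\rho\psi\|\le\eta^6$, and $|\psi|\le\eta^6$ at all but $n$ sites of $\cR$, then $|\psi|\le\eta$ at all but $n\log^2N$ sites of $F$.
\end{lem}

\begin{proof}
Let $G^0$ be the Green's function in \eqref{inj}. Whatever $V|_F$ is, all solutions outside $\cC$ lie in $\mathcal S=G^0\ell^2(\cC\cup F)$. Fix the exceptional set $Y\subset\cR$, $|Y|\le n$. By \eqref{inj}, the map $\psi\mapsto(\Pi_\rho\psi,1_{\cR\setminus Y}\psi)$ is bounded below by $\eta^2/2$ on a subspace of $\mathcal S$ of codimension at most $2n$. Let $\mathcal W\subset\mathcal S$ be spanned by its singular vectors with smaller singular values. Then $\dim\mathcal W\le2n$, and every $\psi$ under consideration is within $\eta^3$ of $\mathcal W$. The space $\mathcal W$ does not depend on $V|_F$.

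We reveal sites of $F$ one at a time, and track the quadratic form
\[Q(\zeta)=\eta^6\|\zeta\|^2+\sum_{x\text{ revealed}}|((H-E)\zeta)(x)|^2,\qquad\zeta\in\mathcal W.\]
If some unrevealed $x\in F$ and some $\zeta\in\mathcal W$ satisfy $|\zeta(x)|^2>\eta^{-2}Q(\zeta)$, reveal $V(x)$. Otherwise stop. With conditional probability at least $\Delta$ we get $|((H-E)\zeta)(x)|\ge\Delta|\zeta(x)|$. In that case $\det Q$ is multiplied by at least $\Delta^2\eta^{-2}\ge1/\eta$. Since $Q$ increases and $\eta^6\le Q\le C$, this can happen at most $14n$ times. So the process stops within $n\log^2N$ steps, except with probability $\exp(-cn\log^2N)$.

When it stops, the projection $\zeta$ of $\psi$ onto $\mathcal W$ has $Q(\zeta)\le C\eta^6$. Hence $|\psi(x)|\le C\eta^2\le\eta$ at every unrevealed site of $F$. A union bound over $Y$ finishes the proof.
\end{proof}

\begin{lem}\label{sep}
Let $\rho\le\ell^{-2}$ and $w=\rho^{-2}$, and let $F$ be $w^3$-separated. Suppose that the bounds of Lemma \ref{glue}{\rm(ii)} hold, and that
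\[\Big|\sum_yG(y,x)\Big|+\|1_\cR G\delta_x\|\ge e^{-1/\rho}\quad\text{for all }x\in F.\]
Then \eqref{inj} holds for every $\eta\le e^{-w}$.
\end{lem}

\begin{proof}
Let $Of=(P_wf,1_\cR f)$. By \eqref{res}, $\|OG\zeta\|$ and $\|OG_w\zeta\|$ agree up to a factor $e^{C\ell}$. Since $\int P_wf=\sum f$, the vectors $OG_w\delta_x$, $x\in F$, have norm at least $e^{-2/\rho}$. They decay at rate $1/w$, so their mutual inner products are at most $e^{-cw^2}$. Thus $\|OG\zeta\|\ge e^{-4/\rho}\|\zeta\|$. By \eqref{low} we may replace $P_w$ by $C\Pi_\rho$, with an error $e^{C\ell-w}\|\zeta\|$.
\end{proof}

From now on in this section $N=L_+$.

\begin{lem}[\textbf{Unique continuation}]\label{uc}
Assume {\rm(\textbf{P2})}. Fix $\cC\subset\T_N$ with $|\cC|\le L^{2d}$, and let $N^{-1/C_1}\le\rho\le1/L$. Outside an event of probability $e^{-\ell}$, if $\T_N$ is fully good, then every solution $\psi$ outside $\cC$ satisfies
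\begin{equation}\label{ucb}
\|\Pi_\rho\psi\|\ge\exp(-\rho^{-C_1})\|\psi\|.
\end{equation}
\end{lem}

\begin{proof}
Say that regular sites are \textit{dense} if every ball of radius $\ell^5$ contains one. By (\textbf{P2}) and independence, this fails with probability at most $e^{-\ell^2}$. Let $w=\rho^{-2}$ and $\eta=\exp(-w^{10dC_*})$. Partition $\T_N\setminus\cC$ into at most $Cw^{3d}$ sets $F$, each $w^3$-separated. A unit solution violating \eqref{ucb} has $\|\Pi_\rho\psi\|\le\eta^{36}$. We show in two steps that such a solution is small at nearly all sites.

{\bf Step 1: Regular sites.} Let $F'$ consist of the $x\in F$ that are regular for some value of $V(x)$. This set is determined by $V$ outside $F$. Fix $V$ outside $F'$. We may assume that some choice of $V|_{F'}$ is fully good. For that choice, \eqref{prof} and $|\kappa|\le Ce^\ell$ give $|\sum_yG(y,x)|\ge e^{-2\ell}$ on $F'$. Apply Lemmas \ref{sep} and \ref{expo} to $F'$, with $\cR=\emptyset$, $n=w^{2d}$, and $\eta^6$ in place of $\eta$. Summing over $F$, we find $|\psi|\le\eta^6$ at all but $w^{6d}$ regular sites.

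{\bf Step 2: All sites.} Fix $V$ outside $F$. This determines the set $\cR$ of regular sites at distance more than $\ell^3$ from $F$. We may assume that some choice of $V|_F$ is fully good with dense regular sites, and we work with that choice. Let $x\in F$. By Lemma \ref{glue}(iii), Lemma \ref{flat} applies to the set $\{x\}$ with parameters $\rho_0$ and $\Phi=\ell^{2a}$. The ball in part (c) has radius at least $\ell^{10}$, so it contains a site $y\in\cR$. By \eqref{field},
\[G(y,x)=G_\ell(y,x)-\langle PG_\ell\delta_y,h_{\delta_x}\rangle.\]
The first term is at most $e^{-c\ell\Phi}$. By \eqref{prof} and Lemma \ref{flat}, the second has modulus at least $\frac12N^{-d}e^{-C\Phi}$. Hence $|G(y,x)|\ge e^{-L}$. Now apply Lemmas \ref{sep} and \ref{expo} with $n=w^{6d}$, and sum over $F$. We get $(H-E)\psi=0$ and $|\psi|\le\eta$ at all but $w^{10d}$ sites.

This contradicts Lemma \ref{sparse}. The excluded events have total probability less than $e^{-\ell}$.
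\end{proof}

\begin{lem}[\textbf{Wegner estimate}]\label{weg}
Assume {\rm(\textbf{P2})}. Fix a union $\cC\subset\T_N$ of at most $J$ cubes, and a potential $U$ on $\cC$. Let $\widetilde G$ be the Green's function $G$ of the potential equal to $U$ on $\cC$ and to $V$ elsewhere. Outside an event of probability $\ell^{-r/8}$, if $V$ is fully good, then
\[\|\widetilde G\|\le e^R,\qquad\|P_R\widetilde GP_R^*\|_{\rm HS}\le R^{3r}.\]
\end{lem}

\begin{proof}
Take $\rho=L^{-20d}$ and $\Phi=2\rho^{-C_1}$. Then \eqref{adm} holds and $W\ge L^{9d}$. By Lemma \ref{uc} we may assume that Lemma \ref{flat} applies. Let $\cC'=\{x\in\cC:U(x)\ne V(x)\}$. On $\ell^2(\cC')$ put $M=(U-V)^{-1}+1_{\cC'}G1_{\cC'}$. If $M$ is invertible, then
\[\widetilde G=G-G1_{\cC'}M^{-1}1_{\cC'}G.\]
Let $\varepsilon=\ell^{-r/4}$. Write the quadratic form $M$ in a basis that is orthonormal for $[\cdot]$. If this matrix has no eigenvalue in $[-\varepsilon,\varepsilon]$, both assertions follow from Lemmas \ref{flat}(a) and \ref{glue}.

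Let $\mathcal E_s$ be the event that $V$ is fully good, that (a)--(c) of Lemma \ref{flat} hold with a given $s$, and that there is such an eigenvalue. It suffices to prove $\PP(\mathcal E_s)\le N^C\varepsilon$.

{\bf Step 1: Linearization.} Condition on $V$ in $\{D<s-3W\}$. Fix one completion $V^0\in\mathcal E_s$; if there is none, we are done. Mark its objects by a superscript $0$. Let $V$ be any fully good completion. Its vector $G_\ell\sigma$ differs from $G_\ell^0\sigma$ by at most $e^{-cs/\ell}\|\sigma\|$, which is negligible by (a).

We have $\cG-\cG^0=-PG_\ell(V-V^0)G_\ell^0P^*$. Its norm is at most $2\ell^{2\tau}$. Its kernel is at most $e^{C\ell}$ and decays at rate $c/\ell$ in each variable away from $\{D\ge s-3W\}$. Splitting each variable at $D=s-1/\gamma$, we get
\[|\langle f,(\cG-\cG^0)f'\rangle|\le C\ell^{2\tau}\|f\|_s\|f'\|_s.\]
The identity $\cK_\infty-\cK_\infty^0=-\cK_\infty(\cG-\cG^0)\cK_\infty^0$ now gives $\|h_\sigma-h^0_\sigma\|\le\ell^{-r/2}[\sigma]^0$. In particular $[\sigma]\le2[\sigma]^0$. With \eqref{neu} it also gives, up to a negligible error,
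\[\langle\sigma,(M-M^0)\sigma'\rangle=\langle h_\sigma,(\cG-\cG^0)h^0_{\sigma'}\rangle.\]
Let $\sigma_1,\dots,\sigma_m$ be a $[\cdot]^0$-orthonormal basis of $\ell^2(\cC')$, where now $m=|\cC'|\le CL^d$. Let $h_i$ be the function $h^\flat_{\sigma_i}$ for $V^0$. By (b), in this basis,
\begin{equation}\label{lin}
M_{ij}=M^0_{ij}+\langle h_i,(\cG-\cG^0)h_j\rangle+O(\ell^{2\tau-r/2}).
\end{equation}

Let $F$ be a maximal $3\ell^3$-separated set of sites in $\{D\ge s-2W\}$. We generate $V$ as follows. Sample it first. Then, for $x\in F$, replace $V(x)$ by an independent copy $V'(x)$ if a fair coin $\beta_x\in\{0,1\}$ equals $1$. Let $e_x$ consist of $V'(x)$ and the original potential in $B(x,\ell^3)$, translated to the origin. The $e_x$ are i.i.d. For an active value $e$, choose its profile $g$ measurably and define
\[X(\xi,e)=-\frac t{1+tg(0)}\,vv^{\mathsf T},\qquad v_i=\langle Pg(\cdot-\xi),h_i\rangle.\]
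Put $X(\xi,e)=0$ for other $e$.

Condition on all $e_x$ and on the coins of inactive sites. If $V_1,V_2$ are two fully good outcomes, then
\[G_\ell(V_2)-G_\ell(V_1)=-\sum_x(V_2-V_1)(x)\,G_\ell(V_2)\delta_x\otimes G_\ell(V_1)\delta_x.\]
The columns on the right are given by \eqref{prof}. With \eqref{lin}, this shows that there is a symmetric matrix $M_1$, independent of the remaining coins, such that on $\mathcal E_s$
\begin{equation}\label{evt}
M_1+\sum_{x\in F}\beta_xX(x,e_x)\quad\text{has an eigenvalue in }[-5\varepsilon,5\varepsilon].
\end{equation}

{\bf Step 2: The characteristic function.} Let $\Omega=\{D\ge s-W\}$. For active $e$, let $\bar X(e)=\pm N^{-d}\int_\Omega X(\xi,e)\,d\xi$, with the sign that makes it nonnegative. By (c), $\bar X(e)\ge N^{-4d}$.

Rado's centerpoint theorem \cite{Rad46} says that every probability measure on $\R^n$ admits a point such that each closed half-space containing it has mass at least $1/(n+1)$. Let $\bar X$ be such a point for the law of $\bar X(e)$, given that $e$ is active. It lies in the closed convex hull of the support, so $\bar X\ge N^{-4d}$. We claim that every real symmetric $\Xi$ with $\|\Xi\|\le Cm^2/\varepsilon$ and $|\Tr\Xi\bar X|\ge1$ satisfies
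\begin{equation}\label{char}
\mathbb E\prod_{x\in F}\big|\cos\big(\tfrac12\Tr\Xi X(x,e_x)\big)\big|\le\exp(-cm^2\ell).
\end{equation}

By (\textbf{P2}), with probability at least $\ell^{-1}(m^2+1)^{-1}$, the value $e$ is active and $|\Tr\Xi\bar X(e)|\ge1$. Fix such an $e$ and put $z(\xi)=\Tr\Xi X(\xi,e)$. Then $|z|\ge1$ somewhere in $\Omega$. On the other hand, (b) gives $|z|<1/2$ wherever $D\ge R^5+W$.

Since $d\ge2$ and $Z$ is $10s_*$-separated, $\Omega$ is connected. It contains points with $D\ge2R^5$. Hence some $\xi\in\Omega$ has $\sup_{B(\xi,W)}|z|=1$. On this ball, (b) gives $|\nabla^kz|\le C_k\ell^r\gamma^{5k/6}$. Take $k=\lceil r\rceil$. Then $z$ is within $C\ell^r\gamma^{k/3}<1/10$ of a polynomial of degree less than $k$. By Markov's inequality for polynomials, $1/2\le|z|\le1$ on a sub-ball of radius $cW$. This sub-ball contains at least $W\ell^{-4}$ sites of $F$. As all $e_x$ have the same law,
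\[\sum_{x\in F}\PP\big(\tfrac12\le|\Tr\Xi X(x,e_x)|\le1\big)\ge\frac{W\ell^{-5}}{m^2+1}\ge m^2\ell.\]
Independence now gives \eqref{char}.

{\bf Step 3: Averaging in the direction $\bar X$.} Add to $\sum_x\beta_xX(x,e_x)$ an independent symmetric matrix with two properties: its norm is at most $\varepsilon$ with probability at least $1/2$, and its characteristic function is supported in $\{\|\Xi\|\le Cm^2/\varepsilon\}$. Independent entries with a rescaled density $c(\sin t/t)^4$ will do. Let $\nu$ be the conditional density of the sum. Let $\mathcal X$ be the set of symmetric $X$ with $\|X\|\le N^C$ for which $M_1+X$ has an eigenvalue in $[-6\varepsilon,6\varepsilon]$. The conditional probability of \eqref{evt} is at most $2\int_{\mathcal X}\nu$.

Fix a real Schwartz function $\vartheta$ with $\hat\vartheta=1$ on $[-1,1]$, and put $\nu_1(X)=\int\nu(X-t\bar X)\vartheta(t)\,dt$. Every eigenvalue of $M_1+X+t\bar X$ increases in $t$ at rate at least $N^{-4d}$. Hence
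\[\Big|\int_{\mathcal X}\nu_1\Big|\le CmN^{4d}\varepsilon.\]
The Fourier transform of $\nu-\nu_1$ is supported on the matrices $\Xi$ covered by \eqref{char}. There it is bounded by a constant times the product of cosines. By Fourier inversion, $\mathbb E\int_{\mathcal X}|\nu-\nu_1|\le\ell^{rm^2}e^{-cm^2\ell}\le\varepsilon$. This proves $\PP(\mathcal E_s)\le N^C\varepsilon$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{msa}]
{\bf Step 1: Resampling.} Tile $\T_N$ by cubes, called blocks. Each cube meets at most $2^d$ blocks. Call a cube \textit{dangerous} if, given $V$ on some subfamily of these blocks, its conditional probability of not being good is at least $\ell^{-p/2}$. This depends only on $V$ in the cube. By (\textbf{P1}) and Markov's inequality, it has probability at most $C\ell^{-p/2}$.

The probability of $8\alpha$ disjoint dangerous cubes is at most $(CN^d\ell^{-p/2})^{8\alpha}\le\ell^{-2\alpha p}$. Otherwise all dangerous cubes lie in a nonempty union $\cC$ of at most $J$ blocks. Let $V^*$ be obtained by resampling $V$ on $\cC$. Given $V$, each cube fails to be good for $V^*$ with probability at most $\ell^{-p/2}$. Indeed, it is either entirely resampled or not dangerous. So $V^*$ is fully good with probability at least $1/2$, and
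\begin{equation}\label{rep}
\PP(\T_N\text{ is not good})\le\ell^{-2\alpha p}+2\sum_\cC\PP(V^*\text{ is fully good},\ V\text{ is not good}).
\end{equation}
Here goodness of $V$ refers to the scale $\ell_+$, and the sum has at most $N^{dJ}$ terms. In each term $\cC$ is deterministic, and $V^*$ is i.i.d.\ and independent of $V|_\cC$.

{\bf Step 2: Proof of (P1).} Fix $\cC$ and let $u=\ell_+$. By merging, split its blocks into groups $\cC_i$ of diameter at most $s$ and mutual distance at least $10s$, where $uR^2\le s\le CuR^2$. Let $V_i$ equal $V$ on $\cC_i$ and $V^*$ elsewhere. Apply Lemma \ref{weg} to $V^*$, for $\cC$ and for each $\cC_i$. Apply Lemma \ref{uc} to $V^*$, for each set $\cC\cup\{x\}$, with $\rho=u^{-A}$. The exceptional events have total probability at most $C\ell^{-r/8}$. We show that outside them $V$ is good whenever $V^*$ is fully good. Then \eqref{rep} is at most $\ell^{-r/20}=\ell_+^{-p}$.

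We have $H_u=H-P_u^*K_{u,\infty}P_u$ and $u^{d-r}R^{3r}\ll1$. A Neumann series gives, for $V$ and for each $V_i$,
\[\|G_u\|\le e^{3R},\qquad\|P_uG_uP_u^*\|_{\rm HS}\le2R^{3r}\le u^\tau.\]
This proves (G2).

Write $Y=V-V^*$, $Y_i=1_{\cC_i}Y$ and $G^*=G_u(V^*)$. Then $G_u(V)=G^*-G^*(1+YG^*)^{-1}YG^*$, where the inverse is taken on $\ell^2(\cC)$. The diagonal blocks of $1+YG^*$ have inverses $1-Y_iG_u(V_i)$, of norm at most $e^{4R}$. Conjugate by the weight $e^{|\cdot-y|/u}$. These inverses then have norm at most $e^{2s/u}$. By Lemma \ref{glue}(ii), the off-diagonal part has norm at most $e^{C\ell-10s/u}$. Hence $|G_u(V)(x,y)|\le\exp(CR^2-|x-y|/u)$, which implies (G1).

Finally, $G(V)\delta_x$ has norm at least $c$, and it is a solution for $V^*$ outside $\cC\cup\{x\}$. Let $w=u^a$. By \eqref{ucb}, \eqref{low}, \eqref{res} and Lemma \ref{glue}(ii) at the scale $u$,
\begin{equation}\label{conv}
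\|P_wG_w\delta_x\|\ge\exp(-w^2u^{-2A}-u^{AC_1}-Cu)\ge\exp(-w^2u^{1-2A}).
\end{equation}
This is (G3).

{\bf Step 3: Proof of (P2).} Suppose that $\T_N$ is fully good and that $0$ is active with profile $g$. Let $g_+=1_{B(0,u^3)}G_u\delta_0$. By Lemma \ref{glue}(ii), $\|g_+\|\le e^{C\ell}$ and $\|(H_u-E)g_+-\delta_0\|\le e^{-cu^2}$. By \eqref{neu} and \eqref{prof},
\[\|P(g_+-g)\|+|g_+(0)-g(0)|\le C\ell^{-r/2}.\]
So $0$ is active at the scale $u$. This happens with probability at least $\ell^{-1}-N^d\ell^{-p}\ge u^{-1}$.
\end{proof}

\section{Validity of (\textbf{P1}) and (\textbf{P2})}
Let $v_0=\min{\rm supp}(\mu)$, and let $E_0=\min\hat T+v_0$ be the lower spectral edge.

\begin{thm}\label{ini}
Let $\ell$ be a large even integer and $\delta=(\log L)^{-2d-3}$. If $|E-E_0|\le\delta$, then {\rm(\textbf{P1})} and {\rm(\textbf{P2})} hold at the scale $\ell$, and hence at all scales $\ell^{\alpha^k}$, $k\ge0$.
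\end{thm}

\begin{proof}
{\bf Step 1: A spectral gap.} For large $r$, the symbol $\hat T$ is an even, $C^2$-small perturbation of $\pm2\sum_j\cos\theta_j$. Hence $\hat T(\theta)-\min\hat T\ge c\,{\rm dist}(\theta,\theta_0+2\pi\Z^d)^2$, where $\theta_0$ is $0$ or $(\pi,\dots,\pi)$.

Let $\mathcal A$ be the event that each ball of radius $\log^2L$ in $\T_L$ contains two sites with $V\ge v_0+\Delta$. Its complement has probability at most $e^{-\log^2L}$. Consider a potential in $\mathcal A$, possibly changed on a $3\log^2L$-separated set. Join each site to a nearby site with $V\ge v_0+\Delta$ by a lattice path. Cauchy-Schwarz along these paths, applied to $e^{i\theta_0\cdot x}f$, gives
\[\|f\|^2\le C(\log L)^{2d+2}\langle f,(H-E_0)f\rangle.\]
So $H_u-E\ge\delta$ for $\ell\le u\le\infty$. This gives (G2), and the Combes-Thomas argument with the weight $e^{|x-y|/\ell}$ gives (G1).

Let $G_u^S$ be the Green's function of $H_u$ restricted to $\T_L\setminus S$, extended by zero. The same argument with the weight $(1+c\delta|x-y|)^{d+2}$ gives, for every $S$,
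\begin{equation}\label{ct}
\sum_y|G_u^S(x,y)|\langle x-y\rangle\le\Gamma:=\delta^{-d-3}.
\end{equation}

{\bf Step 2: Proof of (P2).} On $\mathcal A$ let $f=G_\ell1$. Then $|f|\le\Gamma$. Also $\sum|f|\ge cL^d$, because $(H_\ell-E)f=1$. By translation invariance, $\PP(\mathcal A,\ |f(0)|\ge c)\ge c/\Gamma$. On this event $1_{B(0,\ell^3)}G_\ell\delta_0$ is a profile. Given $V$, we have $|t|\ge\Delta$ with probability at least $\Delta$. If $G_\ell'$ corresponds to $V+t\delta_0$, then $(1+tG_\ell(0,0))(1-tG_\ell'(0,0))=1$, and both factors are $O(\Gamma)$. This proves (\textbf{P2}).

{\bf Step 3: Proof of (G3).} Let $\rho=\ell^{-A}$ and $w=\rho^{-2}$. We show that on $\mathcal A$, outside an event of probability $e^{-\ell}$, the bound \eqref{ucb} holds for solutions outside a given single site. Then (G3) follows as in \eqref{conv}, and (\textbf{P1}) follows by a union bound. We use Lemma \ref{expo} along an increasing chain of sets of sites.

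Put $f^S=G^S1$. Let $s=(C\Gamma)^{1/(r-d)}$, and let $k$ be the number of sites in $B(0,s)$. Then $k\le(\log L)^{1/4}$. For $0\le j\le k$ put $\kappa_j=\Gamma^{-10(k+1-j)}$. Let $Y_j$ be the set of sites $x$ for which there is $S\not\ni x$ with
\[|S|\le j,\qquad{\rm diam}(S\cup\{x\})\le2s,\qquad|f^S(x)|\ge\kappa_{|S|}.\]
For $S=B(x,s)\setminus\{x\}$, the equation for $f^S$ at $x$ and \eqref{ct} give $|f^S(x)|\ge c$. Hence $Y_k=\T_L$.

Let $F$ be $\kappa_0^{-2}$-separated, and fix $V$ outside $F$ so that some completion lies in $\mathcal A$. Then \eqref{ct} holds for every completion. Let $x\in F$. We need two facts.

\textit{(1) If $x\in Y_0$ for one completion, then $|\sum_yG(y,x)|\ge\Gamma^{-2}\kappa_0$ for every completion.} Mark the second completion by a tilde. The resolvent identity and \eqref{ct} give $|f^\emptyset(x)|\le C\Gamma|\tilde f^\emptyset(x)|+C\Gamma^2\kappa_0^2$, which proves the claim.

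\textit{(2) If $j\ge1$ and $x\in Y_j\setminus Y_{j-1}$ for one completion, then there is $y(x)\in B(x,2s)$ such that $y(x)\in Y_{j-1}$ and $|G(y(x),x)|\ge\Gamma^5\kappa_0$ for every completion.} Let $S$ be a set as in the definition of $Y_j$. Then $|S|=j$. For $y\in S$ and $S'=S\setminus\{y\}$ we have $|f^{S'}(x)|<\kappa_{j-1}$, and
\[f^S=f^{S'}-\frac{f^{S'}(y)}{G^{S'}(y,y)}G^{S'}\delta_y,\qquad G^{S'}(y,y)\ge c.\]
So $|f^{S'}(y)|\ge\Gamma^8\kappa_{j-1}$. By the resolvent identity, changing $V|_F$ changes $f^{S'}(y)$ by at most $C\Gamma|f^{S'}(x)|+C\Gamma^2\kappa_0^2\le C\Gamma\kappa_{j-1}$. Thus $S\subset Y_{j-1}$ for every completion.

Next, $f^S-f^\emptyset=G\sigma$, where $\sigma$ is supported in $S$ and $|\sigma|\le C\Gamma$. Since $|f^\emptyset(x)|<\kappa_0$, some $y\in S$ has $|G(y,x)|\ge\Gamma^7\kappa_0$. For any other completion, $|G(y,x)|\le C\Gamma|\tilde G(y,x)|+C\Gamma^2\kappa_0^2$. This proves (2).

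Let $F_j$ be the set of $x\in F$ that lie in $Y_j\setminus Y_{j-1}$ for some completion, with $Y_{-1}=\emptyset$. If $F$ is $w^3$-separated, then (1) and Lemma \ref{sep} give \eqref{inj} for $F_0$, with $\cR=\emptyset$. For $j\ge1$, the matrix $(G(y(x),x'))_{x,x'\in F_j}$ has off-diagonal row and column sums at most $C\Gamma\kappa_0^2$. So (2) gives \eqref{inj} for $F_j$, with $\cR=\{y(x):x\in F_j\}\subset Y_{j-1}$.

Put $\eta_j=\exp(-6^{k-j}w^{10dC_*})$. Since $6^{k+1}\le w$, a unit solution violating \eqref{ucb} has $\|\Pi_\rho\psi\|\le\eta_0^6$. Partition the torus, without the given site, into $w^3$-separated sets, and apply Lemma \ref{expo} to each $F_0$. We get $|\psi|\le\eta_0$ at all but $n_0=w^{6d}$ sites of $Y_0$. For $j=1,\dots,k$ in turn, use a partition into at most $C\kappa_0^{-2d}$ sets that are $\kappa_0^{-2}$-separated. We get $|\psi|\le\eta_j$ at all but $n_j=C\kappa_0^{-2d}n_{j-1}\log^2L$ sites of $Y_j$. Since $n_k\le\ell n_0<w^{10d}$, this contradicts Lemma \ref{sparse}.
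\end{proof}

\section{Proof of Theorem \ref{mthm}}
Fix a large $\ell_0$ and the corresponding $\delta$ in Theorem \ref{ini}. Put
\[\ell_k=\ell_0^{\alpha^k},\qquad L_k=\ell_k^b,\qquad N_k=300d^2L_{k+1},\qquad B_k=B(0,30d^2L_k).\]
The torus $\T_{N_k}$ carries the potential of the box of side $N_k$ centered at $0$. Since (G1) allows exponentially large values, the usual argument with Shnol's theorem is not available. Instead we separate eigenvalues by amounts that depend on their eigenfunctions.

\begin{lem}\label{eig}
Let $\ell=\ell_k$ and $L=L_k$. Let $(E_i,\varphi_i)$ be orthonormal eigenpairs of $H_\ell$ on $\T_{N_k}$ spanning the spectral subspace of $(-\infty,E_0+\delta/2]$. Give them the weights $q_i=(\|P_\ell\varphi_i\|^2+e^{-2\ell})^{1/2}$. On an event $\mathcal F_k$ of probability at least $1-\ell^{-p/2}$, there are sites $x_i$ with
\begin{gather}
|\varphi_i(x)|\le\exp(-c(|x-x_i|-dL)/\ell),\label{loc}\\
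|E_i-E_j|\ge\ell^{-4\tau}\max(q_i,q_j)^2\quad\text{if }|x_i-x_j|\ge10d^2L.\label{spa}
\end{gather}
\end{lem}

\begin{proof}
All $E_i$ are within $\delta/2$ of $E_0$. For a given cube, consider the set of $E\in[E_0-\delta,E_0+\delta]$ at which (G1) fails. It is closed. By Cramer's rule it has at most $L^C$ components. If the sets of two cubes meet, then one of them contains the left endpoint of a component of the other. For disjoint cubes this has probability at most $L^C\ell^{-p}$, by independence and (\textbf{P1}). We exclude it for all disjoint pairs.

If the cube centered at $x$ satisfies (G1) at $E_i$, then pairing \eqref{param} with $\varphi_i$ gives
\[|\varphi_i(x)|\le\tfrac12\max_ye^{-c|x-y|/\ell}|\varphi_i(y)|.\]
So (G1) fails at a maximum point $x_i$ of $|\varphi_i|$. It also fails at a maximum point of $e^{c|x-x_i|/\ell}|\varphi_i(x)|$, which must then be within $dL$ of $x_i$. This proves \eqref{loc}.

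Now consider $H_\ell$ on a torus of side $10dL$, with all its eigenvalues $E_j'$ and weights $q_j'$. We claim that for $|E-E_0|\le3\delta/4$,
\begin{equation}\label{rw}
\PP\big(|E_j'-E|\le\ell^{-3\tau}q_j'^2\text{ for some }j\big)\le L^C\ell^{-p}.
\end{equation}
Let $m(t)=\sum_jq_j'^2/(E_j'-t)$. If the torus is fully good at the energy $t$, then $|m(t)|\le CL^d\ell^{2\tau}$ by Lemma \ref{glue}(i). Suppose the event in \eqref{rw} occurs, and choose a dyadic number $\eta$ between $\ell^{-3\tau}q_j'^2$ and twice this. On $[E-\eta,E+\eta]$ we have $m'\ge\ell^{3\tau}/(8\eta)$, and $m$ has at most $CL^d$ poles. So the fully good energies fill less than half of this interval. By Fubini and (\textbf{P1}), that has probability at most $CL^d\ell^{-p}$ for each $\eta$. There are at most $C\ell$ values of $\eta$, so \eqref{rw} follows.

Apply \eqref{rw} to each pair of disjoint boxes of side $10dL$, taking for $E$ the eigenvalues of the other box, and exclude these events. By \eqref{loc}, $\varphi_i$ is an approximate eigenfunction of the box centered at $x_i$, with error $e^{-cL/\ell}$. Expanding it in eigenfunctions, we find an eigenvalue of this box within $e^{-\ell^2}$ of $E_i$ whose weight is at least $cL^{-d}q_i$. This gives \eqref{spa}.
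\end{proof}

Fix $n$. Let $\psi$ be a unit eigenfunction of $H_{\ell_n}$ on $\T_{N_n}$, with eigenvalue $E\le E_0+\delta/4$. For $k\le n$ put $h_k=K_{\ell_k,\ell_n}P_{\ell_k}\psi$, so that
\begin{equation}\label{eqk}
(H_{\ell_k}-E)\psi=-P_{\ell_k}^*h_k.
\end{equation}
Call $\psi$ \textit{$k$-centered} if
\[\|1_{B_k^c}\psi\|\le\ell_k^{-r/4},\qquad\|1_{2B_k}h_k\|\le\ell_k^{-r/4}\big(\|1_{B_k}P_{\ell_k}\psi\|+e^{-2\ell_k}\big).\]

\begin{lem}\label{desc}
Let $k<n$ and assume $\mathcal F_k$. If $\psi$ is $(k+1)$-centered, then either $\psi$ is $k$-centered or $|\psi(0)|\le\ell_k^{-r/4}$.
\end{lem}

\begin{proof}
Write $\ell=\ell_k$, $L=L_k$, $u=\ell_{k+1}$ and $P=P_\ell$. Put
\[\varpi=\exp(-{\rm dist}(\cdot,B_{k+1})/u),\qquad Q=\|\varpi P\psi\|+e^{-2\ell}.\]
With $\phi=\phi_{\sqrt{u^2-\ell^2}}$ we have $h_k=K_{\ell,u}P\psi+\phi*h_{k+1}$ and $P_u\psi=\phi*P\psi$. Since $\psi$ is $(k+1)$-centered, it follows that
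\begin{equation}\label{hq}
\|\varpi h_k\|\le\ell^{-r/2}Q.
\end{equation}
Restrict $\psi$ and $h_k$ to $2B_{k+1}$ and regard them on the torus of side $N_k$. Then \eqref{eqk} holds up to an error of $\varpi$-weighted norm at most $e^{-\ell^2}$.

Let $\Theta$ be the projection onto the span of the $\varphi_i$, and write $\psi=\sum_ic_i\varphi_i+\psi^\perp$. We have $H_\ell+\Theta-E\ge\delta/4$. By \eqref{loc} and Schur's test, conjugation by $\varpi$ changes $H_\ell$ and $\Theta$ by at most $L^{d+2}/u\ll\delta$ in norm. Applying $1-\Theta$ to \eqref{eqk}, we get $\|\varpi\psi^\perp\|\le\ell^{1-r/2}Q$.

Let $\varpi_i=\varpi(x_i)$. By \eqref{loc}, $\|\varpi^{\pm1}\varphi_i\|\le2\varpi_i^{\pm1}$ and $\|\varpi^{\pm1}P\varphi_i\|\le2\varpi_i^{\pm1}q_i$. Pairing \eqref{eqk} with $\varphi_i$ gives
\begin{equation}\label{ci}
\varpi_i|c_i||E_i-E|\le C\ell^{-r/2}q_iQ.
\end{equation}
Let $j$ maximize $\varpi_iq_i|c_i|$. Since $\|\varpi\psi\|\ge1/2$ and $q_i\ge e^{-\ell}$, we have $Q\le CN_k^d\varpi_jq_j|c_j|$. Thus $|E_j-E|\le\ell^{-r/3}q_j^2$ by \eqref{ci}.

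If $|x_i-x_j|\ge10d^2L$, then \eqref{spa} gives $|E_i-E|\ge\frac12\ell^{-4\tau}\max(q_i,q_j)^2$. For these $i$, \eqref{ci} yields
\[\varpi_i|c_i|\le CN_k^d\ell^{4\tau-r/2},\qquad\varpi_iq_i|c_i|\le C\ell^{4\tau-r/2}Q.\]
Let $\psi'$ be the sum of $c_i\varphi_i$ over the remaining $i$. Then $\|\varpi(\psi-\psi')\|\le\ell^{-r/3}$ and $\|\varpi P(\psi-\psi')\|\le Q/4$.

If $|x_j|>15d^2L$, then $\psi'(0)=O(e^{-\ell^2})$ by \eqref{loc}, and so $|\psi(0)|\le\ell^{-r/4}$. Otherwise $\psi'$ and $P\psi'$ have norm $O(e^{-\ell^2})$ outside $B_k$. This gives the first condition for being $k$-centered. It also gives $Q\le2(\|1_{B_k}P\psi\|+e^{-2\ell})$, and then the second condition follows from \eqref{hq}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{mthm}]
Let $y\in B_{k+1}\setminus B_k$. Assume that $\mathcal F_j$ holds for all $j\ge k$; this fails with probability at most $2\ell_k^{-p/2}$. Let $n>k$, and let $\psi$ run over the orthonormal eigenfunctions of $H_{\ell_n}$ on $\T_{N_n}$ with eigenvalues at most $E_0+\delta/4$.

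Since $h_n=0$, \eqref{loc} shows that each $\psi$ is $n$-centered or has $|\psi(0)|\le\ell_n^{-r/4}$. We now descend through the scales with Lemma \ref{desc}. If the descent reaches the scale $k$, then $|\psi(y)|\le\ell_k^{-r/4}$. If it fails at a scale $j<n$, then $\psi$ is $(j+1)$-centered and $|\psi(0)|\le\ell_j^{-r/4}$. By orthonormality, at most $CL_j^d$ of the $\psi$ are $j$-centered. Therefore
\[\sum_\psi|\psi(0)\psi(y)|\le C\sum_{j\ge k}L_{j+1}^d\ell_j^{-r/4}\le\ell_k^{-r/5}.\]

Extended by zero to $\ell^2(\Z^d)$, these operators converge strongly to $H$ as $n\to\infty$. So the measure $\langle\delta_y,1_{(\cdot)}(H)\delta_0\rangle$ has total variation at most $\ell_k^{-r/5}$ on $(-\infty,E_0+\delta/4)$. Its total variation is always at most $1$, so the expectation is at most $3\ell_k^{-p/2}$. Since $|y|\le C\ell_k^{\alpha b}$, translation invariance gives \eqref{dl} at the lower edge, with $c_d=1/(40\alpha^2b)$ and a smaller $\delta$. Both signs of $T$ were allowed, so the upper edge follows as well.

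By \eqref{dl}, almost surely $\sum_y\langle y\rangle^{c_dr/2}\sup_f|\langle\delta_y,(f1_I)(H)\delta_x\rangle|<\infty$ for every $x$. Taking $f(E)=e^{-itE}$, the RAGE theorem shows that the spectrum in $I$ is pure point. Taking $f=1_{\{E\}}$ shows that the vectors $1_{\{E\}}(H)\delta_x$ have the asserted decay. They span the eigenspaces, and the Gram-Schmidt process preserves the decay.
\end{proof}

\appendix
\section{}
The first lemma says that if both $f$ and $Tf$ are concentrated near a few points, then the low frequencies of $f$ are small.

\begin{lem}\label{anti}
Let $Z\subset\T_N$ have at most $n$ points, and let $C\le s\le cN/n$. Suppose that $|f|\le1$, that $f$ is supported within distance $s$ of $Z$, and that $|Tf|\le\epsilon$ at all sites at distance at least $2s$ from $Z$. Put $\bar\epsilon=s^d(\epsilon+e^{-cs})$, with $c$ small.
\begin{itemize}
\item[(a)] $|\hat f(\theta)|\le CN^{d+r}e^{Cns|\theta|}\,\bar\epsilon^{\,(2n)^{-C}}$.
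\item[(b)] There are an integer $C_0=C_0(d)$ and a constant $C(n)$ such that, if $C(n)s^{C_0}\le N$, then for some $t\le C(n)s^{C_0}$ and all $\theta$,
\[|\hat f(\theta)|\le C(n)N^dt^re^{3t|\theta|}\,\bar\epsilon.\]
\end{itemize}
\end{lem}

\begin{proof}
We may assume $\bar\epsilon\le1$. Extend $f$ and $Z$ periodically, and put
\[U(x,t)=\sum_{y\in\Z^d}f(y)(|x-y|^2+t^2)^{-r/2},\qquad h=U(\cdot,0).\]
Let $D(X)$ be the distance from $X\in\R^{d+1}$ to $Z\times\{0\}$. If $D(X)\ge2s$, then $U$ is holomorphic and bounded by $C$ in the complex ball of radius $D(X)/10$ about $X$. It is even in $t$ and solves
\begin{equation}\label{ext}
{\rm div}(|t|^{r+1-d}\nabla U)=0.
\end{equation}
We use four facts. In this proof, all exponents and all ratios of radii depend only on $d$.

(1) The Fourier transform of $(|x|^2+t^2)^{-r/2}$ is $c\int_0^\infty e^{-u^2|\theta|^2-t^2/4u^2}u^{d-r-1}du$. Keep only the range where $u^2$ lies between $t^2/(1+t|\theta|)$ and twice this. We get the lower bound $ct^{d-r}e^{-3t|\theta|}$. Hence, for $t\ge1$,
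\[|\hat f(\theta)|\le CN^dt^re^{3t|\theta|}\sup_x|U(x,t)|.\]

(2) At real points with $D\ge4s$ we have $|h|\le C\bar\epsilon$. Indeed, $|h|\le\epsilon$ at the nearby lattice points. Use Lagrange interpolation in each coordinate at $2k$ consecutive integers, where $k=[cs]$. On the middle interval the basis polynomials are bounded by an absolute constant. By Cauchy's estimate the remainder is $O(e^{-k})$.

(3) Let a function be holomorphic and bounded by $M$ in a complex ball with real center. Suppose it is bounded by $\epsilon'$ on a real ball of comparable radius inside the concentric ball of half the radius. Then it is bounded by $\epsilon'^{\,\vartheta}M^{1-\vartheta}$ on that half-size complex ball, with $\vartheta>0$. This follows from the two-constants theorem, applied in one variable at a time.

(4) By \eqref{ext}, $U=\sum_j\beta_jt^{2j}(-\Delta_x)^jh$ with $0<\beta_j\le1/(2j)!$. So if $|h|\le\epsilon'$ on the complex ball of radius $\varrho$ about $x$, then Cauchy's estimate gives $|U(x,t)|\le2\epsilon'$ for $|t|\le c\varrho$.

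\textit{Proof of} (a). Each $x$ is within $t=Cns$ of a point $x_0$ with $D(x_0,0)\ge10s$. By (2)--(4), $|U|\le C\bar\epsilon^{\,\vartheta}$ on a real $(d+1)$-dimensional ball of radius $cs$ about $(x_0,0)$. Join this point to $(x_0,t)$, and then to $(x,t)$, by $O(\log2n)$ balls with radii comparable to $D$. Applying (3) along this chain gives $|U(x,t)|\le C\bar\epsilon^{\,(2n)^{-C}}$. Now use (1).

\textit{Proof of} (b). For $t\ge4s$ let $M(t)=\bar\epsilon+\sup_{D\ge t}|U|$, the supremum being over real points. Consider a ball of radius $\varrho$ in $\{D\ge t\}$ whose center $X$ has height $0$ or $2\varrho$. The $x$-derivatives of $U$ also solve \eqref{ext}, and Caccioppoli's inequality for \eqref{ext} has a constant independent of $r$. Apply it $k$ times on shrinking balls. Then use the weighted mean value property at height $0$, or the interior sup bound at height $2\varrho$. We get
\[|\nabla_x^kU(X)|\le C(C(d)k/\varrho)^kM(t).\]
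So $U$ is holomorphic in $x$ and bounded by $CM(t)$ within complex distance $c(d)\varrho$ of $X$.

Together with (2)--(4), this gives a constant $\Lambda=\Lambda(d)\ge2$ such that
\begin{equation}\label{hol}
|U(x,t')|\le C\bar\epsilon^{\,\vartheta}M(t)^{1-\vartheta}\quad\text{if }D(x,0)\ge\Lambda t\text{ and }|t'|\le2t.
\end{equation}
Call $t$ \textit{isolated} if no two points of $Z$ have distance in $[t,20\Lambda t]$. For such $t$, every $x$ is within $3\Lambda t$ of a ball of radius $t$ on which $D(\cdot,0)\ge\Lambda t$. Apply (3) to $U(\cdot,2t)$ along a chain of bounded length. The bound \eqref{hol} extends, with a smaller $\vartheta$, to the whole plane of height $2t$. By the maximum principle it extends to all greater heights. Hence
\[M(2\Lambda t)/\bar\epsilon\le C(M(t)/\bar\epsilon)^{1-\vartheta}\quad\text{for isolated }t.\]
Among the scales $t=4s(2\Lambda)^j\le cN$, at most $Cn^2$ are not isolated. The function $M$ is nonincreasing, and $\log(M(4s)/\bar\epsilon)\le s$. After $C(d)(n^2+\log s)$ steps we therefore reach $M(t)\le C\bar\epsilon$. Now use (1).
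\end{proof}

\begin{lem}\label{sparse}
There is an integer $C_*=C_*(d)$ with the following property. Let $N$ be large and $\log N\le n\le N^{1/C_*}$. Then no unit vector $\psi$ on $\T_N$ satisfies both $(H-E)\psi=0$ and $|\psi|\le\exp(-n^{C_*})$ at all but $n$ sites.
\end{lem}

\begin{proof}
Suppose that $\psi$ does. Let $Z$ be the exceptional set and $f=1_Z\psi$. Then $|Tf|\le C\exp(-n^{C_*})$ outside $Z$, and $|f(x_0)|\ge N^{-d}$ for some $x_0\in Z$. Apply Lemma \ref{anti}(a) with $s=n^{C_*-2}$. If $C_*$ is large, we get
\[|\hat f(\theta)|\le\exp(-sn^{-C})\quad\text{for }|\theta|\le\rho:=n^{-C},\]
where $C$ does not depend on $C_*$.

For each $z\in Z\setminus\{x_0\}$, choose $\theta_z\in\frac{2\pi}N\Z^d$ with $|\theta_z|\le\rho/n$ and $|1-e^{i\theta_z\cdot(x_0-z)}|\ge c\rho/n$. The trigonometric polynomial
\[\prod_{z\in Z\setminus\{x_0\}}\frac{1-e^{i\theta_z\cdot(x-z)}}{1-e^{i\theta_z\cdot(x_0-z)}}\]
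equals $\delta_{x_0}$ on $Z$. Its frequencies lie in $B(0,\rho)$, and its coefficients have $\ell^1$ norm at most $n^{Cn}$. Pairing it with $f$ gives $N^{-d}\le n^{Cn}\exp(-sn^{-C})$. This is false for large $C_*$.
\end{proof}

\end{document}
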